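\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ga}{\Gamma}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[The period of a primitive graph at large loop order]
{The period of a primitive $\phi^4$ graph and its growth at large loop order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periods of the primitive graphs of $\phi^4$ theory in four dimensions. We prove that every such graph with $L$ loops has period greater than $(3/2)^{L+1}$. We show that the mean period is $(3/2)^{L+o(L)}$, so that the smallest, the typical and the mean period all have the same exponential growth rate. We deduce that the primitive part of the beta function has the Borel radius of convergence predicted by Lipatov's instanton computation.
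\end{abstract}

\maketitle

\section{Introduction}

The period of a primitive graph is the integral of the inverse square of its Kirchhoff polynomial over all choices of edge lengths, taken up to scaling. In quantum field theory, it is the contribution of the graph to the beta function, and it does not depend on the renormalization scheme. Periods of $\phi^4$ graphs were tabulated by O. Schnetz \cite{S}. Few infinite families have been evaluated. The best known is that of the zig-zag graphs, whose periods are $4^{L+o(L)}$ at $L$ loops by a theorem of F. Brown and Schnetz \cite{BS}.

In 1977, L. N. Lipatov \cite{Li} predicted the large order behavior of $\phi^4$ perturbation theory by a formal saddle point computation. A. McKane, D. Wallace and O. de Alcantara Bonfim \cite{MWB} carried it out for the beta function in minimal subtraction. The primitive graphs alone are expected to reproduce this behavior (see \cite{KP}, \cite{Mc} and Conjecture~\ref{conj}). This requires the mean period to have exponential growth rate $3/2$. The prediction has been examined numerically in \cite{KP}, \cite{Ba}, \cite{BaT} and \cite{BF}.

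Lipatov's growth rate was justified by T. Spencer \cite{Sp} on a lattice, by S. Breen \cite{Br} in two dimensions, and by J. Magnen and V. Rivasseau \cite{MR} in three dimensions. In four dimensions, C. de Calan and Rivasseau \cite{CR} showed that the Borel transform has a positive radius of convergence. Later, Magnen, Nicol\`o, Rivasseau and S\'en\'eor \cite{MNRS} proved an upper bound with Lipatov's constant for the renormalized massive theory. For a single period, E. Panzer \cite{P} gave upper and lower estimates in terms of the Hepp bound, which differ by an exponential factor. To our knowledge, no lower bound with Lipatov's constant was known for the periods, even on average, and the growth rate of the smallest period was also unknown.

In this paper, we determine both growth rates. We show that every primitive graph $G$ with $L$ loops satisfies
$$P(G)>(3/2)^{L+1}$$
(Theorem~\ref{thm lower}). For this we move the integral to the four-sphere and follow how it changes when one edge is added. We then show that the mean period is $(3/2)^{L+o(L)}$ (Theorem~\ref{thm mean}), so the base $3/2$ cannot be improved. For this we contract the subgraphs that live at a single scale, and apply the sharp Sobolev inequality to what is inside them. The idea of combining a multiscale expansion with the Sobolev inequality is due to \cite{MR} and \cite{MNRS}; we give a complete proof in the present massless setting. Our results establish the exponential order in Conjecture~\ref{conj}. They do not establish the power of $L$ in it.

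\section{The period and the large order conjecture}\label{sec def}

In this section, we recall the definition of the period and state the conjecture. Then we write the period as an integral over the sphere.

Let $G$ be a simple $4$-regular graph with vertex set $\{1,\dots,n\}$, where $n\geq5$. For a set $A$ of vertices, let $\partial A$ be the number of edges of $G$ with exactly one end in $A$, and let $G[A]$ be the induced subgraph. We call $G$ \textit{primitive} if
\begin{equation}\label{eqn prim}
\partial A\geq 6 \qquad\text{whenever } 2\leq |A|\leq n-2 .
\end{equation}
These are the completed primitive graphs of \cite{S}. We denote the set of all such labeled graphs by $\cG_n$.

Throughout, $\ga$ is the graph obtained from $G\in\cG_n$ by deleting the vertex $n$. It is connected by (\ref{eqn prim}), it has $2n-4$ edges, and its first Betti number is $L:=n-2$. We call $L$ the \textit{number of loops} of $G$.

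We write $dx$ for Lebesgue measure on $\RR^4$ divided by $\pi^2$, so the unit ball has measure $\frac12$. Choose two vertices $a\ne b$ of $\ga$ and two points $x_a\neq x_b$ of $\RR^4$. The \textit{period} of $G$ is
\begin{equation}\label{eqn period}
P(G)=|x_a-x_b|^4\int \prod_{uv\in E(\ga)}\frac{1}{|x_u-x_v|^2}\prod_{v\in V(\ga)\setminus\{a,b\}}dx_v .
\end{equation}
This number is finite, and it depends only on the isomorphism class of $G$. It agrees with the integral of the inverse square of the Kirchhoff polynomial of $\ga$. See \cite{S} for these facts.

The mean period and the primitive part of the $L$-loop coefficient of the beta function (taken without its sign) are
$$\overline P_L=\frac{1}{|\cG_n|}\sum_{G\in\cG_n}P(G),\qquad
\beta_L=\frac{48\,n}{n!}\sum_{G\in\cG_n}P(G).$$
Thus each isomorphism class is weighted by its symmetry factor $1/|\mathrm{Aut}(G)|$.

Let $B_n=(4n-1)!!/24^n$. The enumeration of primitive graphs (see \cite{Bo}, and \cite{Wo} for the connectivity of random regular graphs) gives
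\begin{equation}\label{eqn count}
|\cG_n|\sim e^{-15/4}B_n\sim \frac{e^{-15/4}}{\sqrt2\,\pi n}\Big(\frac23\Big)^n (n!)^2 .
\end{equation}
The instanton prediction can be stated as follows.

\begin{conjecture}[\cite{Li}, \cite{MWB}, \cite{KP}, \cite{Mc}]\label{conj}
There is a constant $c>0$ such that $\beta_L\sim c\,L^{9/2}L!$. Equivalently, $\overline P_L\sim c'L^{5/2}(3/2)^L$ for some $c'>0$.
\end{conjecture}

Let $S^4\subset\RR^5$ be the unit sphere, with uniform probability measure $\sigma$ and north pole $p$. Let $\xi:\RR^4\to S^4\setminus\{p\}$ be the inverse stereographic projection, and put $\Omega(x)=2/(1+|x|^2)$. Then
\begin{equation}\label{eqn stereo}
\begin{gathered}
|\xi(x)-\xi(y)|^2=\Omega(x)\Omega(y)|x-y|^2,\\
|\xi(x)-p|^2=2\Omega(x),\qquad \Omega^4\,dx=\tfrac83\,d\sigma .
\end{gathered}
\end{equation}
For fixed $\xi'$ and uniform $\xi$, the variable $s=|\xi-\xi'|^2/4$ has density $6s(1-s)$ on $[0,1]$. Hence
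\begin{equation}\label{eqn means}
\int\frac{d\sigma(\xi)}{|\xi-\xi'|^2}=\frac34,\qquad
\int\log|\xi-\xi'|^2\,d\sigma(\xi)=\log4-\frac56 .
\end{equation}

For $M\geq1$, we define
$$K(\xi,\xi')=\frac{4}{3\,|\xi-\xi'|^2},\qquad K_M=\min(K,M).$$
Both are nondecreasing functions of $\xi\cdot\xi'$, both are at least $\frac13$, and $K$ has mean $1$. The kernel $K$ is the Green's function, with respect to $\sigma$, of the conformal Laplacian $1-\frac12\Delta$. So it acts on the spherical harmonics of degree $l$ by the eigenvalue
$$\lambda_l=\frac{2}{(l+1)(l+2)} .$$
For a finite simple graph $H$, we define its \textit{amplitude} by
$$Z(H)=\int\prod_{uv\in E(H)}K(\xi_u,\xi_v)\prod_{v\in V(H)}d\sigma(\xi_v)\ \in(0,\infty].$$
The \textit{truncated amplitude} $Z_M(H)$ is defined in the same way with $K_M$ in place of $K$. Both are multiplicative over disjoint unions.

\begin{lemma}\label{lem sphere}
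Let $G\in\cG_n$, and let $\xi_1,\xi_2,\xi_n$ be the vertices of an equilateral triangle inscribed in a great circle. Then
$$P(G)=3^6\Big(\frac83\Big)^{n-3}\int\prod_{uv\in E(G)}\frac1{|\xi_u-\xi_v|^2}\prod_{v=3}^{n-1}d\sigma(\xi_v).$$
\end{lemma}
\begin{proof}
In (\ref{eqn period}) take $a=1$, $b=2$, and $x_1=-x_2$ of length $1/\sqrt3$. Put $\xi_v=\xi(x_v)$ for $v<n$, and $\xi_n=p$. Then $\xi_1,\xi_2,\xi_n$ form a triangle of the required kind. Since $G$ is $4$-regular, (\ref{eqn stereo}) gives
$$\prod_{uv\in E(\ga)}|x_u-x_v|^{-2}=2^4\prod_{v<n}\Omega(x_v)^4\prod_{uv\in E(G)}|\xi_u-\xi_v|^{-2}.$$
We have $\Omega(x_1)=\Omega(x_2)=\frac32$ and $|x_1-x_2|^4=\frac{16}{9}$. As $2^4\cdot(\frac32)^8\cdot\frac{16}9=3^6$, the formula follows.
\end{proof}

\section{How the amplitude changes by adding an edge}\label{sec lower}

In this section, we prove the lower bound. The first lemma uses a standard reflection argument. It is the polarization of Baernstein and Taylor \cite{BT}, or Wolff's embedding of Ising spins \cite{W} followed by Griffiths' first inequality. The monotonicity of two-point densities that it yields appears in the work of Cohen-Alloro and Peled \cite{CP}.

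\begin{lemma}\label{lem reflect}
Let $u\ne v$ be vertices of a simple graph $H$. Let $\rho_M(\xi,\xi')$ be the integral defining $Z_M(H)$, with $\xi_u=\xi$ and $\xi_v=\xi'$ held fixed. Then $\rho_M$ is a nondecreasing function of $\xi\cdot\xi'$.
\end{lemma}
\begin{proof}
By orthogonal invariance, $\rho_M$ depends only on $\xi\cdot\xi'$. Suppose $\xi\cdot\xi'>\xi\cdot\xi''$. Let $m$ be the unit vector in the direction of $\xi'-\xi''$, and let $\theta$ be the reflection in $m^\perp$. Then $\theta\xi'=\xi''$, and both $\xi$ and $\xi'$ lie in the hemisphere $S_+=\{\zeta: m\cdot\zeta>0\}$.

Describe the position of each vertex $i$ by a point $\zeta_i\in S_+$ and a sign $\epsilon_i$. The position is $\zeta_i$ if $\epsilon_i=1$, and $\theta\zeta_i$ if $\epsilon_i=-1$. Since
$$\zeta_i\cdot\theta\zeta_j=\zeta_i\cdot\zeta_j-2(m\cdot\zeta_i)(m\cdot\zeta_j)\leq\zeta_i\cdot\zeta_j,$$
the factor of an edge $ij$ equals $a_{ij}+b_{ij}\epsilon_i\epsilon_j$, where $a_{ij},b_{ij}\geq0$ depend only on $\zeta_i,\zeta_j$. With $\zeta_u=\xi$ and $\zeta_v=\xi'$, we get
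$$\rho_M(\xi,\xi')-\rho_M(\xi,\xi'')=\int\sum_{\epsilon:\ \epsilon_u=1}\epsilon_v\prod_{ij\in E(H)}(a_{ij}+b_{ij}\epsilon_i\epsilon_j)\prod_{i\neq u,v}d\sigma(\zeta_i).$$
Expand the product. The sum of any monomial in the signs is either zero or positive, so the integrand is nonnegative.
\end{proof}

\begin{proposition}\label{prop monotone}
If $H'$ is a subgraph of a simple graph $H$, then $Z(H)\geq Z(H')\geq1$. If $H'$ is a cycle, then $Z(H')>1$.
\end{proposition}
\begin{proof}
Let $uv$ be an edge of $H$, and apply Lemma~\ref{lem reflect} to $H-uv$. The functions $K_M$ and $\rho_M$ are nondecreasing in the same real variable. By Chebyshev's inequality,
$$Z_M(H)=\iint K_M\,\rho_M\,d\sigma\,d\sigma\geq Z_M(H-uv)\iint K_M\,d\sigma\,d\sigma .$$
Monotone convergence as $M\to\infty$ gives $Z(H)\geq Z(H-uv)$. An isolated vertex contributes the factor $1$, so the first assertion follows by deleting edges one at a time.

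For a cycle of length $k$, the limit $\rho$ of $\rho_M$ is the kernel of the $(k-1)$-st power of the operator $K$. It has mean $1$, and it is not almost everywhere constant since $\lambda_1\neq0$. As $K$ is strictly increasing, Chebyshev's inequality for $K$ and $\rho$ is strict.
\end{proof}

\begin{theorem}\label{thm lower}
Let $G\in\cG_n$, and let $H$ be obtained from $G$ by deleting the vertices $1$, $2$ and $n$. Then
$$P(G)\geq\frac{e^5}{64}\Big(\frac32\Big)^{L-1}Z(H).$$
In particular, $P(G)>(3/2)^{L+1}$.
\end{theorem}
\begin{proof}
Suppose $i$ edges of $G$ have both ends in $\{1,2,n\}$, so $i\leq3$. Then $12-2i$ edges join this set to $H$, and $H$ has $2n-12+i$ edges. In Lemma~\ref{lem sphere}, an edge of the first kind contributes $\frac13$, and an edge of $H$ contributes $\frac34K$. An edge of the second kind contributes at least $\frac14$, which shows that $Z(H)$ is finite.

Consider the probability measure with density $Z(H)^{-1}\prod_{uv\in E(H)}K(\xi_u,\xi_v)$. It is invariant under simultaneous rotations, so each $\xi_v$ is uniformly distributed. By Jensen's inequality and (\ref{eqn means}), the product of the factors of the second kind has expectation at least $(e^{5/6}/4)^{12-2i}$. Therefore,
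\begin{equation*}
\begin{split}
P(G)&\geq3^{6-i}\Big(\frac83\Big)^{n-3}\Big(\frac34\Big)^{2n-12+i}\Big(\frac{e^{5/6}}4\Big)^{12-2i}Z(H)\\
&=\Big(\frac{e^{5/3}}{4}\Big)^{6-i}\Big(\frac32\Big)^{n-3}Z(H).
\end{split}
\end{equation*}
Since $e^{5/3}>4$ and $i\leq3$, this gives the first inequality. The second follows from Proposition~\ref{prop monotone} and $e^5>144$.
\end{proof}

\begin{example}
The complete graph on five vertices has $L=3$ and period $6\zeta(3)=7.21\ldots$, while $(3/2)^4=5.0625$.
\end{example}

Many short cycles force an exponentially larger period.

\begin{corollary}\label{cor cycles}
For each $k\geq3$ there is $z_k>1$ with the following property. If $G\in\cG_n$ contains $t\geq 3$ vertex-disjoint cycles of length at most $k$, then $P(G)>z_k^{\,t-3}(3/2)^{L+1}$.
\end{corollary}
\begin{proof}
At least $t-3$ of the cycles lie in $H$. Apply Proposition~\ref{prop monotone} to their union, and use Theorem~\ref{thm lower}.
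\end{proof}

\section{Power counting after contracting subgraphs}\label{sec power}

We now turn to the upper bound. In this section, we prove a power counting estimate for the quotients of $\ga$. The method is that of Feldman, Magnen, Rivasseau and S\'en\'eor \cite{FMRS}.

Let $G\in\cG_n$, and let $\cP$ be a partition of $V(\ga)$ into at least two parts. Let $F$ be the set of edges of $\ga$ joining different parts. Contracting each part to a point gives a connected multigraph with edge set $F$. For $j\in\ZZ^F$ and $A\in\cP$, let $j_A$ be the least value of $j_e$ over the edges $e\in F$ at $A$. Put
$$S(j)=\sum_{A\in\cP}\ \sum_{e\in F\text{ at }A}(j_e-j_A).$$
Consider the families $(y_A)_{A\in\cP}$ of points of $\RR^4$ in which the part containing the vertex $1$ is placed at $0$. Let $\mathrm{Vol}(j)$ be the measure of the set of such families with $|y_A-y_B|\leq2^{j_e}$ whenever $e\in F$ joins $A$ to $B$. Finally, put
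$$W(j)=\mathrm{Vol}(j)\prod_{e\in F}2^{-2j_e}\prod_{A\in\cP}2^{(\partial A-4)j_A}.$$
Note that $\partial A$ is computed in $G$, so it includes the edges to the vertex $n$.

\begin{lemma}\label{lem power}
We have $W(j)\leq2^{-S(j)/3}$. Consequently, for every $J\in\ZZ$,
$$\sum_{j:\ \max_e j_e=J}2^{S(j)/6}\,W(j)\leq100^{|F|}.$$
\end{lemma}
\begin{proof}
Since $\sum_A\partial A=2|F|+4$, adding the same integer to all $j_e$ changes neither $W$ nor $S$. So we may assume $\max_e j_e=0$.

For an integer $k<0$, a \textit{$k$-cluster} is a connected component, with at least one edge, of the multigraph formed by the edges with $j_e\leq k$. A part $A$ lies in a $k$-cluster exactly when $j_A\leq k$. The greedy algorithm gives a spanning tree $T$ which restricts to a spanning tree of every $k$-cluster. Integrating along $T$ gives $\mathrm{Vol}(j)\leq\prod_{e\in T}2^{4j_e}$.

For a $k$-cluster $Q$ with $p_Q$ parts and $f_Q$ edges, put $h_Q=\sum_{A\in Q}\partial A-2f_Q$. Writing each integer $m\leq0$ as $-\#\{k<0: m\leq k\}$, we obtain
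\begin{equation*}
\begin{split}
\log_2W(j)&\leq-\sum_{k<0}\sum_Q\Big(4(p_Q-1)-2f_Q+\sum_{A\in Q}(\partial A-4)\Big)\\
&=-\sum_{k<0}\sum_Q(h_Q-4).
\end{split}
\end{equation*}
The number $h_Q$ counts the pairs $(A,e)$ such that $A\in Q$, the edge $e$ leaves $A$, and either $j_e>k$ or $e$ ends at the vertex $n$. If $Q$ misses some part, then $h_Q\geq6$ by (\ref{eqn prim}). If $Q$ contains all parts, then $h_Q\geq4+2$, because some edge has $j_e=0$. In both cases $h_Q-4\geq h_Q/3$. A pair $(A,e)$ with $e\in F$ is counted once for each $k$ with $j_A\leq k<j_e$. Hence $\sum_k\sum_Qh_Q\geq S(j)$, which proves the first assertion.

By connectedness, $j$ is determined by $J$ and the $2|F|$ nonnegative integers $j_e-j_A$. So the sum in the second assertion is at most $(1-2^{-1/6})^{-2|F|}\leq100^{|F|}$.
\end{proof}

Next we apply this to the partition into single vertices. For a configuration $x=(x_v)_{v\in V(\ga)}$ of distinct points, an edge $e=uv$ of $\ga$, and a vertex $v$ of $\ga$, put
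$$j_e=\lceil\log_2|x_u-x_v|\rceil,\qquad j_v=\min_{e\ni v}j_e,\qquad S(x)=\sum_v\sum_{e\ni v}(j_e-j_v).$$
Let $X_G$ be the set of configurations with $x_1=0$ and $\max_ej_e=0$. We give it the measure
$$d\nu=\prod_{uv\in E(\ga)}|x_u-x_v|^{-2}\prod_{v=2}^{n-1}dx_v .$$
Let $X_G'$ be the subset of $X_G$ where $S(x)\leq108n$.

\begin{corollary}\label{cor crude}
For every $G\in\cG_n$, we have $P(G)\leq2^{18n}$ and $P(G)\leq1+\nu(X_G')$.
\end{corollary}
\begin{proof}
Put $r=|x_2|$ and rescale all points by $1/r$. The radial part of $\nu$ becomes $2\,dr/r$. For each rescaled configuration, $r$ ranges over an interval of the form $(r_0/2,r_0]$. Thus $\nu(X_G)=2\log2\cdot P(G)\geq P(G)$.

We have $|x_u-x_v|^{-2}\leq4\cdot2^{-2j_e}$ for $e=uv$. So Lemma~\ref{lem power} gives
$$\int_{X_G}2^{S(x)/6}\,d\nu\leq400^{2n}\leq2^{18n}.$$
It follows that $\nu(X_G)\leq2^{18n}$ and $\nu(X_G\setminus X'_G)\leq1$.
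\end{proof}

\section{Comparing the period with the truncated amplitude}\label{sec compare}

In this section, we show that for all but a negligible set of graphs, the period is bounded by $(3/2)^nZ_M(G)$ up to a small exponential factor. The argument is a discrete form of concentration-compactness \cite{Lio}. Most vertices gather at a bounded number of places and scales, and few edges join the resulting groups.

Let $\cD$ be the graph whose vertices are the half-open dyadic cubes of $\RR^4$. Two distinct cubes are adjacent if one is the parent of the other, or if they have the same size and their closures meet. Every cube has $1+16+80=97$ neighbors.

Let $x\in X'_G$. For $v\in V(\ga)$, let $q_v$ be the cube of side $2^{j_v}$ containing $x_v$. For an edge $e=uv$ of $\ga$, the cubes of side $2^{j_e}$ containing $x_u$ and $x_v$ are equal or adjacent. Passing through them, we get a walk $\gamma_e$ in $\cD$ from $q_u$ to $q_v$, of length $|\gamma_e|\leq(j_e-j_u)+(j_e-j_v)+1$. Hence
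\begin{equation}\label{eqn length}
\sum_{e\in E(\ga)}|\gamma_e|\leq S(x)+2n\leq110n .
\end{equation}
We also set $q_n=q_1$. For a cube $a$, let $n_a$ be the number of vertices $v$ of $G$ with $q_v=a$.

Fix $\delta,\eta\in(0,1)$. A cube $a$ is \textit{heavy} if $n_a\geq\eta n$, and a vertex $v$ is \textit{light} if $q_v$ is not heavy. We call $G$ \textit{scattered} if some $x\in X'_G$ has more than $\delta n$ light vertices.

\begin{lemma}\label{lem scattered}
For each $\delta\in(0,1)$ there is $\eta\in(0,1)$, with $1/\eta$ an integer, such that for all $n$ the periods of the scattered graphs in $\cG_n$ have sum at most $B_n$.
\end{lemma}
\begin{proof}
Let $G$ be scattered, and let $x$ be a configuration which shows this. Dilation by a power of $2$ is an automorphism of $\cD$. Applying one to all the cubes $q_v$, we may assume $q_1=[0,1)^4$.

Choose an Euler tour $w_1,\dots,w_{2n}$ of $G$ with $w_1=1$. Each vertex occurs twice in it, and it determines $G$. By (\ref{eqn length}), each of the four edges at the vertex $n$ joins cubes at distance at most $110n$. So the sequence $q_{w_1},\dots,q_{w_{2n}}$ is traced by a walk of length at most $550n$ in $\cD$. Record the moves of this walk, with a separator at the end of each step of the tour. This is a word of length at most $552n$ in $98$ letters. Hence there are at most $99^{552n}$ possible sequences of cubes.

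Such a sequence determines the numbers $n_a$. There are at most $n!/\prod_an_a!$ maps $v\mapsto q_v$ with these multiplicities. For each of them, there are at most $\prod_an_a^{2n_a}$ ways to choose $w_1,\dots,w_{2n}$. Since $n_a!\geq(n_a/e)^{n_a}$, the product of these two numbers is at most
$$e^nn^n\prod_an_a^{n_a}=e^nn^n\prod_{v=1}^nn_{q_v}\leq e^nn^{2n}\eta^{\delta n}.$$
So at most $(99^{552}e\,\eta^\delta)^nn^{2n}$ graphs are scattered.

Each of them has period at most $2^{18n}$, by Corollary~\ref{cor crude}. Also $B_n\geq(2n)!/24^n\geq45^{-n}n^{2n}$. Therefore any sufficiently small $\eta$ has the required property.
\end{proof}

The next lemma deals with a single group of vertices.

\begin{lemma}\label{lem group}
Let $A\subset V(\ga)$, $a\in A$, $r\in\ZZ$ and $R\geq0$. Fix $x_a$, and let $I_A(r)$ be the integral of $\prod_{uv\in E(G[A])}|x_u-x_v|^{-2}$ over the points $x_v$, $v\in A\setminus\{a\}$, subject to
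$$|x_v-x_a|\leq2^r\ \ (v\in A),\qquad |x_u-x_v|\geq2^{r-3R-1}\ \ (uv\in E(G[A])).$$
If $M\geq2^{6R+6}$, then
$$I_A(r)\leq2\cdot3^{\partial A}\,2^{(\partial A-4)r}\Big(\frac32\Big)^{|A|}Z_M(G[A]).$$
\end{lemma}
\begin{proof}
The graph $G[A]$ has $2|A|-\partial A/2$ edges. By homogeneity, $I_A(r)=2^{(\partial A-4)r}I_A(0)$. The number $I_A(0)$ does not depend on $x_a$, so it equals twice its integral over $|x_a|\leq1$. In that integral all points satisfy $|x_v|\leq2$, so $\Omega(x_v)\geq\frac25$. On each edge we have $K\leq\frac43\cdot\frac{25}{4}\cdot2^{6R+2}\leq M$. Now (\ref{eqn stereo}) gives
$$I_A(0)\leq2\Big(\frac52\Big)^{\partial A}\Big(\frac83\Big)^{|A|}\Big(\frac34\Big)^{2|A|-\partial A/2}Z_M(G[A]).$$
Since $\frac52\sqrt{4/3}<3$, this proves the lemma.
\end{proof}

\begin{theorem}\label{thm compare}
Let $\delta\in(0,1)$, and let $\eta$ be as in Lemma~\ref{lem scattered}. There are constants $C$ and $M$, depending only on $\delta$, such that every $G\in\cG_n$ which is not scattered satisfies
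$$P(G)\leq1+C\Big(\frac{2^{101}e}{\delta}\Big)^{\delta n}\Big(\frac32\Big)^nZ_M(G).$$
\end{theorem}
\begin{proof}
Choose an integer $t_0$ with $\sum_{t=1}^{t_0}1/t\geq110/(\delta\eta)$. Put $R_0=3t_0/\eta$ and $M=2^{6R_0+6}$. By Corollary~\ref{cor crude}, it is enough to bound $\nu(X_G')$.

We first attach a partition of $V(\ga)$ to each $x\in X'_G$. There is at least one heavy cube, and there are at most $1/\eta$ of them. Let $f$ be the distance in $\cD$ to the set of heavy cubes. Let $F_t$ be the set of edges $e$ for which $\gamma_e$ has a step between $\{f=t\}$ and $\{f=t+1\}$. By (\ref{eqn length}), $\sum_t|F_t|\leq110n$. So $t|F_t|\leq\delta\eta n$ for some $t\in\{1,\dots,t_0\}$. Take the least such $t$, and put $R=3t/\eta$. Then
\begin{equation}\label{eqn cut}
3\leq R\leq R_0,\qquad R\,|F_t|\leq3\delta n,\qquad |F_t|\leq\delta n .
\end{equation}

Let $U=\{v\in V(\ga):f(q_v)\leq t\}$. The vertices of $\ga$ outside $U$ are light, so there are at most $\delta n$ of them. If $e\notin F_t$ has an end in $U$, then all of $\gamma_e$ lies in $\{f\leq t\}$. Hence each component of $\ga-F_t$ is contained in $U$ or disjoint from $U$. Let $\cP$ consist of the components contained in $U$, together with the single vertices outside $U$. We call a part \textit{large} if it has at least two vertices. Let $F$ be the set of edges of $\ga$ joining different parts, and let $F'\subset F$ consist of those with an end in a large part. Then
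\begin{equation}\label{eqn F}
F'\subset F_t,\qquad |F|\leq|F_t|+4\delta n\leq5\delta n .
\end{equation}

The partition is determined by $F_t$ and by a choice among the at most $|F_t|+1$ components of $\ga-F_t$. So the number of pairs $(t,\cP)$ that occur is at most
\begin{equation}\label{eqn pairs}
t_0\,2^{\delta n+1}\sum_{k\leq\delta n}\binom{2n}{k}\leq2t_0\Big(\frac{4e}{\delta}\Big)^{\delta n}.
\end{equation}
Fix such a pair, and let $Y$ be the set of $x\in X'_G$ which produce it.

Next we describe the configurations in $Y$. For a part $A$, let $a$ be its least vertex, and put $y_A=x_a$. Suppose $A$ is large. The cubes $q_v$ with $v\in A$ lie in one connected component of $\{f\leq t\}$. This component is a union of at most $1/\eta$ balls of radius $t$, so its diameter is at most $(2t+1)/\eta\leq R$. It follows that, for $v\in A$,
$$|j_v-j_a|\leq R,\qquad |x_v-y_A|\leq2(R+1)2^{j_a+R}\leq2^{j_a+2R}.$$
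With $r_A=j_a+2R$, this gives
\begin{equation}\label{eqn inside}
\begin{aligned}
|x_v-y_A|&\leq2^{r_A} &&\text{for all } v\in A,\\
j_e&\geq r_A-3R &&\text{for all $e\in E(\ga)$ with an end in } A.
\end{aligned}
\end{equation}
Thus the points of $A$ lie in the domain of the integral $I_A(r_A)$ of Lemma~\ref{lem group}. Note also that $r_A\geq-1$ if $G[A]$ contains an edge with $j_e=0$, since that edge is longer than $\frac12$.

Now we bound $\nu(Y)$. Suppose first that $\cP$ has at least two parts. Define $i\in\ZZ^F$ by $i_e=j_e+4R$ for $e\in F'$, and $i_e=j_e$ for $e\in F\setminus F'$. As in \S\ref{sec power}, let $i_A$ be the least value of $i_e$ at $A$. By (\ref{eqn inside}), the following hold:
\begin{itemize}
\item $|y_A-y_B|\leq2^{i_e}$ if $e\in F$ joins $A$ to $B$, since $1+2^{3R+1}\leq2^{4R}$.
\item $r_A\leq i_A$ for every large part $A$.
\item $-1\leq\max_ei_e\leq4R$, since an edge with $j_e=0$ lies either in $F$ or inside a large part.
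\end{itemize}
The edges of $F$ contribute at most $4^{|F|}2^{8R|F'|}\prod_{e\in F}2^{-2i_e}$ to the density of $\nu$. We fix $i$ and the numbers $r_A$, integrate inside the large parts, and then integrate over the points $y_A$. This gives
$$\nu(Y)\leq4^{|F|}2^{8R|F'|}\sum_{i}\mathrm{Vol}(i)\prod_{e\in F}2^{-2i_e}\prod_{A\text{ large}}\ \sum_{r\leq i_A}I_A(r),$$
where $i$ runs over the vectors with $-1\leq\max_ei_e\leq4R$. A large part has $\partial A\geq6$ by (\ref{eqn prim}). Hence, by Lemma~\ref{lem group},
$$\sum_{r\leq i_A}I_A(r)\leq4^{\partial A}\,2^{(\partial A-4)i_A}\Big(\frac32\Big)^{|A|}Z_M(G[A]).$$
The other parts have $\partial A=4$, so the sum over $i$ reduces to $\sum_iW(i)$. This is at most $(4R+2)100^{|F|}$ by Lemma~\ref{lem power}. Moreover $\sum_A\partial A=2|F|+4$, and $K_M\geq\frac13$ implies
$$\prod_{A\text{ large}}Z_M(G[A])\leq3^{|F|+4}Z_M(G).$$
Combining these estimates, and then using (\ref{eqn cut}), (\ref{eqn F}) and $19200<2^{15}$, we obtain
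\begin{equation}\label{eqn Y}
\begin{split}
\nu(Y)&\leq12^4(4R+2)\,19200^{|F|}\,2^{8R|F'|}\Big(\frac32\Big)^nZ_M(G)\\
&\leq12^4(4R_0+2)\,2^{99\delta n}\Big(\frac32\Big)^nZ_M(G).
\end{split}
\end{equation}

Suppose instead that $\cP$ has the single part $A=V(\ga)$. Then $\partial A=4$ and $-1\leq r_A\leq3R$. Lemma~\ref{lem group} gives $\nu(Y)\leq2\cdot3^8(3R+2)(3/2)^nZ_M(G)$, so the last bound in (\ref{eqn Y}) holds again. Multiplying it by (\ref{eqn pairs}) completes the proof.
\end{proof}

\section{The mean period and the beta function}\label{sec mean}

In this section, we average the truncated amplitude over all graphs, and then collect the consequences. We use the sharp Sobolev inequality on $S^4$ (see \cite{A}, \cite{Be}). It says that a smooth real function $\phi$, with components $\phi_l$ in the spaces of spherical harmonics, satisfies
\begin{equation}\label{eqn sobolev}
\Big(\int\phi^4\,d\sigma\Big)^{1/2}\leq\int\Big(\phi^2+\frac12|\nabla\phi|^2\Big)d\sigma=\sum_{l\geq0}\frac1{\lambda_l}\int\phi_l^2\,d\sigma .
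\end{equation}

\begin{lemma}\label{lem average}
For each fixed $M$, we have $\sum_{G\in\cG_n}Z_M(G)\leq e^{o(n)}B_n$.
\end{lemma}
\begin{proof}
Let $\varepsilon>0$, and let $\Pi_l$ be the kernel of the projection onto the harmonics of degree $l$. For $0<s<1$, the Poisson operator $\sum_ls^l\Pi_l$ has a positive kernel. Its image of the continuous kernel $K_M$ tends to $K_M$ uniformly as $s\to1$. Since $K_M\leq K$, for some $s$ we have
$$K_M\leq\frac\varepsilon2+\sum_{l\geq0}s^l\lambda_l\Pi_l$$
everywhere. This series converges uniformly. So for some $l_0$, the kernel
$$\widetilde K=\varepsilon+\sum_{l\leq l_0}s^l\lambda_l\Pi_l$$
satisfies $\widetilde K\geq K_M>0$. It is positive semidefinite, of some finite rank $d$, and its eigenvalue in degree $l$ is at most $(1+\varepsilon)\lambda_l$.

Let $Y_1,\dots,Y_d$ be an orthonormal basis of real spherical harmonics of degree at most $l_0$, with eigenvalues $\mu_1,\dots,\mu_d$ under $\widetilde K$. Let $g$ be a standard Gaussian vector in $\RR^d$. Then $\phi=\sum_k\sqrt{\mu_k}\,g_kY_k$ is a Gaussian field with covariance $\widetilde K$.

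By Wick's formula, $\EE(\int\phi^4d\sigma)^n$ is a sum over the pairings of $4n$ half-edges. Each term is the amplitude, with kernel $\widetilde K$, of the resulting multigraph. All terms are positive, and each simple $4$-regular graph arises from $24^n$ pairings. Thus
\begin{equation*}
\begin{split}
24^n\sum_{G\in\cG_n}Z_M(G)&\leq\EE\Big(\int\phi^4\,d\sigma\Big)^n\\
&\leq(1+\varepsilon)^{2n}\,\EE|g|^{4n},\qquad\text{by (\ref{eqn sobolev});}\\
&=(1+\varepsilon)^{2n}(4n-1)!!\prod_{k=0}^{2n-1}\frac{d+2k}{1+2k}.
\end{split}
\end{equation*}
The last product is at most $(2en)^d$. Since $d$ does not depend on $n$ and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{theorem}\label{thm mean}
We have $\displaystyle\lim_{L\to\infty}\big(\overline P_L\big)^{1/L}=\frac32$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm lower}, $\overline P_L>(3/2)^{L+1}$. For the other direction, fix $\delta\in(0,1)$. Lemma~\ref{lem scattered}, Theorem~\ref{thm compare} and Lemma~\ref{lem average} give
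$$\sum_{G\in\cG_n}P(G)\leq B_n+|\cG_n|+\Big(\frac{2^{101}e}{\delta}\Big)^{\delta n}\Big(\frac32\Big)^ne^{o(n)}B_n .$$
By (\ref{eqn count}), the upper limit of $(\overline P_L)^{1/L}$ is at most $\frac32(2^{101}e/\delta)^\delta$. This tends to $\frac32$ as $\delta\to0$.
\end{proof}

\begin{corollary}\label{cor min}
The smallest period of a primitive graph with $L$ loops is $(3/2)^{L+o(L)}$. For each $\varepsilon>0$, all but an exponentially small proportion of the graphs $G\in\cG_{L+2}$ satisfy
$$\Big(\frac32\Big)^{L+1}<P(G)<\Big(\frac32+\varepsilon\Big)^L .$$
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm lower} and \ref{thm mean} with Markov's inequality.
\end{proof}

\begin{corollary}\label{cor beta}
There is $c>0$ such that
$$c\,L^2\,L!\leq\beta_L\leq e^{o(L)}\,L!\,.$$
In particular, the Borel transform $\sum_{L\geq3}\beta_Lz^L/L!$ has radius of convergence exactly $1$, as Conjecture~\ref{conj} predicts.
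\end{corollary}
\begin{proof}
By (\ref{eqn count}), $\beta_L$ is asymptotic to a positive constant times $(L+2)!\,(2/3)^L\,\overline P_L$. Now apply Theorems~\ref{thm lower} and \ref{thm mean}.
\end{proof}

\begin{remark}
The lower bound in Corollary~\ref{cor beta} is smaller than the conjectured value by a factor of order $L^{5/2}$, and the upper bound has an unspecified subexponential factor. We have not closed either gap.
\end{remark}

\end{document}
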